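\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=0.92in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\hh}{\mathsf h}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wk}[1]{\lVert#1\rVert_{\mathrm w}}

\begin{document}

\title[Projective L\'evy Area in Banach Spaces]{Projective L\'evy Area of Wiener Processes in Banach Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Wiener process in a Banach space has a canonical rough
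path lift in the Hilbertian tensor norm. In particular, every Wiener process
in $C(K)$ has a canonical lift in the projective norm, with no condition on
its covariance. Brownian area lies at the endpoint of the underlying
inequality, which holds exactly for coefficients in the Dixmier--Macaev
ideal. In an arbitrary Banach space we give two sufficient conditions for a
projective lift: a log-log integral test for the small-ball probabilities,
and convergence of a Cameron--Martin expansion with weights $\sqrt{\log k}$.
The first is necessary in $2$-uniformly convex spaces and the second in spaces
of type~$2$. This decides the existence of the projective lift for every
Wiener process in every $L^p$, $1\le p\le\infty$. When these criteria fail,
some linear equation in a Hilbert space has no stochastic flow. The upper
bounds remove a small Cameron--Martin component from each Fourier mode, and the
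universal one then uses Talagrand's convex hull theorem. The lower bounds use
random test forms.
\end{abstract}

\maketitle

\section{Introduction}

A differential equation driven by a Wiener process $W$ can be solved path by
path once the L\'evy area of $W$ is known
\cite{Lyons1998,LyonsQian2002,FrizHairer2020}. If $W$ takes values in a
Banach space $E$, the area must be placed in a completion of $E\otimes E$.
General smooth vector fields require the projective completion, since only
there does every bounded bilinear map act continuously.
Ledoux--Lyons--Qian \cite{LLQ2002} construct the area under the
\emph{exactness} condition
\begin{equation}\label{eq:exact}
 \E\Bigl\|\sum_{m\le N}G_m\otimes G_m'\Bigr\|\le CN^{a}
 \qquad\text{for some }a<1,
\end{equation}
where the $G_m,G'_m$ are independent copies of $W_1$. They verify
\eqref{eq:exact} in the injective norm for all Gaussian measures, and in the
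projective norm for particular ones. Dereich \cite{Dereich2010} proves support
and large deviation theorems for the lift whenever it exists, and gives a
sufficient condition based on compact embeddings. These works leave open which
Wiener processes have a projective area; see also
\cite[Chapter~4]{LyonsQian2002}.

For Hilbert spaces the answer is due to Zhao. By \cite{ZhaoWeak}, the area of
a continuous semimartingale is always of weak trace class, while that of a
Wiener process need not be of trace class. By \cite[Theorem~2]{ZhaoSpectra},
a Wiener process has a canonical projective lift if and only if its covariance
has finite entropy. Both papers work with determinants and singular values,
which are not available in a Banach space.

We study the Banach-space problem. In $C(K)$ the obstruction found in Hilbert
space disappears: every Wiener process has a projective lift, even when
\eqref{eq:exact} fails. The reason is a cancellation of two logarithms. The
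first $n$ Fourier coefficients of the area sum to about $\log n$, while
Talagrand's theorem \cite{Talagrand1987} generates any bounded Gaussian
process from variables whose $n$th variance is of order $1/\log n$. The
resulting estimate holds in every Banach space for the Hilbertian tensor
norm, which on $C(K)$ is equivalent to the projective norm. For
$2$-uniformly convex spaces and for spaces of type $2$ we obtain two necessary
and sufficient conditions. They agree in Hilbert space but differ in general.

Some of the devices below adapt known ones. The Fourier basis in time is the
one used in \cite{ZhaoWeak}, and splitting a Gaussian vector into a
finite-dimensional part and a small remainder is a familiar way of checking
\eqref{eq:exact}. The passage from small balls to Cameron--Martin
approximation through Borell's inequality follows Kuelbs--Li
\cite{KuelbsLi1993}. Our test forms are modelled on the random projections of
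Figiel--Tomczak-Jaegermann \cite{FTJ1979}.

Let $E$ be a real Banach space, and let $W$ be a centered Wiener process on
$[0,1]$ with values in a separable subspace of $E$. Write $\mu$ for the law of
$G=W_1$, $(H,|\cdot|)$ for its Cameron--Martin space, $u:H\to E$ for the
inclusion, and
\[
 \varphi(\eps)=-\log\mu\{x:\|x\|\le\eps\}
\]
for the small-ball function. The $\gamma_k$ are independent standard normal
variables. For a finite family in a Banach space put
\[
 \wk{(x_i)}=\sup_{\sum a_i^2\le1}\Bigl\|\sum_i a_ix_i\Bigr\|
 =\sup_{\|x^*\|\le1}\Bigl(\sum_i\langle x_i,x^*\rangle^2\Bigr)^{1/2}.
\]
The projective and Hilbertian norms of $Z\in E\otimes E$ are
\[
 \|Z\|_\pi=\inf\sum_i\|x_i\|\,\|x'_i\|,\qquad
 \|Z\|_\hh=\inf\wk{(x_i)}\wk{(x'_i)}\le\|Z\|_\pi,
\]
with infima over representations $Z=\sum_ix_i\otimes x_i'$. The norm $\hh$ is
that of factorization through a Hilbert space, also written $\gamma_2$ or
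$w_2$. It is unchanged when $E$ is replaced by a larger space, and
Grothendieck's inequality says that $\|\cdot\|_\pi\le K_G\|\cdot\|_\hh$ on
$\ell_\infty^n\otimes\ell_\infty^n$ \cite{DefantFloret1993,Pisier2012}.
Recall that $E$ is an $\mathcal L_\infty$-space if, for some $\Lambda$, each
finite-dimensional subspace lies in one that is $\Lambda$-isomorphic to some
$\ell^n_\infty$. Examples are $C(K)$, $c_0$ and $L^\infty$. In such a space
\begin{equation}\label{eq:GT}
 \|Z\|_\hh\le\|Z\|_\pi\le K_G\Lambda^2\|Z\|_\hh .
\end{equation}
For a random tensor and a norm $\tau$, write
$\|Z\|_{2,\tau}=(\E\|Z\|_\tau^2)^{1/2}$. We put
$x\wedge x'=x\otimes x'-x'\otimes x$.

For a partition $D$ of $[0,1]$, let $W^D$ be the polygonal interpolation of
$W$. With $W_{s,t}=W_t-W_s$, set
\[
 A^D_{s,t}=\tfrac12\int_s^tW^D_{s,r}\wedge dW^D_r,\qquad
 \mathbb W^D_{s,t}=\tfrac12W^D_{s,t}\otimes W^D_{s,t}+A^D_{s,t}.
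\]
We say that $W$ has a \emph{canonical $\tau$-lift} if there is an
$E\widehat\otimes_\tau E$-valued process
$\mathbb W_{s,t}=\frac12W_{s,t}\otimes W_{s,t}+A_{s,t}$ such that
\[
 \sup_{s<t}\frac{\|W_{s,t}-W^D_{s,t}\|}{(t-s)^\alpha}
 +\sup_{s<t}\frac{\|\mathbb W_{s,t}-\mathbb W^D_{s,t}\|_\tau}{(t-s)^{2\alpha}}
 \longrightarrow0\qquad\text{in }L^p
\]
as the mesh of $D$ tends to zero, for all $\alpha<1/2$ and $p<\infty$. Then
$(W,\mathbb W)$ is a geometric rough path. Lemma~\ref{lem:lift} shows that
this property already follows from convergence in probability of the dyadic
areas $A^D_{0,1}$.

\section{Main results and proofs}

The first result requires no assumption on $\mu$.

\begin{theorem}\label{thm:universal}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Every Wiener process in every Banach space has a canonical $\hh$-lift,
and $\|A_{0,1}\|_{2,\hh}\le C\,\E\|W_1\|^2$ with an absolute constant $C$.
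Every Wiener process in an $\mathcal L_\infty$-space, in particular in $C(K)$,
has a canonical projective lift.
\item For $\lambda_1\ge\lambda_2\ge\dots\ge0$, up to absolute constants,
\[
 \sup_{E,\,\mu,\,N}
 \frac{\bigl\|\sum_{m\le N}\lambda_mG_m\otimes G'_m\bigr\|_{2,\hh}}{\E\|G\|^2}
 \asymp\sup_{n\ge1}\frac{\lambda_1+\dots+\lambda_n}{\log(n+1)} .
\]
\end{enumerate}
\end{theorem}

The right side of (ii) is the norm of the Dixmier--Macaev ideal. The
coefficients of Brownian area are of order $1/m$, so there is no room to
spare. Every Banach space embeds isometrically in some $C(K)$. Hence every
Wiener process is a projective rough path in a larger space, and it has a
canonical lift in every tensor norm that respects subspaces.

For the second result assume $\dim H=\infty$. Given an orthonormal basis
$(e_k)$ of $H$, let $\Pi_n$ be the orthogonal projection onto the closed span
of $\{e_k:k>n\}$. Call the basis \emph{regular} if $\|u\Pi_n\|=O(n^{-\delta})$
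for some $\delta>0$. We show below that regular bases exist whenever $E$ has
finite cotype, and so whenever it has nontrivial type. The space $E$ is
\emph{$2$-uniformly convex} if it has an equivalent norm whose modulus of
convexity is at least $c\eps^2$. Consider the conditions
\begin{gather}
 \int_0^1\eps\log\bigl(1+\varphi(\eps)\bigr)\,d\eps<\infty,\tag{S}\label{eq:S}\\
 \sum_{k\ge1}\sqrt{\log k}\;\gamma_ke_k\quad\text{converges a.s.\ in }E.
 \tag{L}\label{eq:L}
\end{gather}

\begin{theorem}\label{thm:criteria}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item In any Banach space, $W$ has a canonical projective lift if \eqref{eq:S}
holds, or if \eqref{eq:L} holds for some orthonormal basis of $H$.
\item Let $E$ be $2$-uniformly convex and $(e_k)$ any regular basis. Then $W$
has a canonical projective lift if and only if \eqref{eq:S} holds, if and only
if
\begin{equation}\label{eq:T}
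 \sum_{n\ge1}\frac1n\,\E\Bigl\|\sum_{k>n}\gamma_ke_k\Bigr\|^2<\infty.\tag{T}
\end{equation}
\item Let $E$ have type $2$ and $(e_k)$ be any regular basis. Then $W$ has a
canonical projective lift if and only if \eqref{eq:L} holds.
\item If $E$ has nontrivial type and $W$ has a canonical projective lift, then
$\eps^2\log\varphi(\eps)\to0$ as $\eps\downarrow0$. Every infinite-dimensional
space of nontrivial type carries a Wiener process with no such lift.
\end{enumerate}
\end{theorem}

Lebesgue spaces, Sobolev spaces and Schatten classes of exponent $p$ fall under
(ii) for $1<p\le2$ and under (iii) for $2\le p<\infty$. In $L^p$ we have
$\E\|\sum\gamma_kx_k\|^2\asymp\|\sum x_k^2\|_{p/2}$ for $p<\infty$. Thus, for
a regular basis, the projective lift exists exactly in the following cases:
\[
 \begin{array}{ll}
 p=1\text{ or }p=\infty:&\text{always};\\[3pt]
 1<p\le2:&\sum_n n^{-1}\bigl\|\sum_{k>n}e_k^2\bigr\|_{p/2}<\infty;\\[3pt]
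 2\le p<\infty:&\bigl\|\sum_k(\log k)\,e_k^2\bigr\|_{p/2}<\infty.
 \end{array}
\]
The case $p=1$ is elementary. The space $L^1\widehat\otimes_\pi L^1$ is $L^1$
of the product, so Fubini's theorem gives \eqref{eq:exact} with $a=1/2$, and
summation over dyadic blocks gives Lemma~\ref{lem:lift}(b) below. For $p=2$
and covariance eigenvalues $q_1\ge q_2\ge\cdots$, both criteria read
$\sum q_k\log k<\infty$, which is the Hilbert-space result of
\cite{ZhaoSpectra}. For $p\ne2$ they differ. If $G=(\sigma_k\gamma_k)$ in
$\ell_p$, $1<p<\infty$, and
$\sigma_k^p=k^{-1}(\log k)^{-1-p/2}(\log\log k)^{-\eta}$ for large $k$, the
lift exists if and only if $\eta>\min\{1,p/2\}$. We do not obtain a single
necessary and sufficient condition for all Banach spaces. For general spaces
of nontrivial type, the gap between \eqref{eq:S} and (iv) remains.

The criteria also decide when all linear equations have flows. Linear
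equations without a flow go back to Skorokhod; see \cite{GoldysPeszat}. In (ii)
below the coefficient $f(W)$ is a Wiener process in the operator norm.

\begin{corollary}\label{cor:flows}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Suppose that $W$ has a canonical projective lift, as it does whenever
$E=C(K)$. Let $V$ be any Banach space and $f\in C_b^3(V;\mathcal L(E,V))$. The
solutions of $dY=f(Y)\,dW^D$ converge in probability, uniformly in time and in
the initial point, to a flow of homeomorphisms of $V$. For bounded linear
$f:E\to\mathcal L(V)$, the solution operators of $dY=f(dW^D)Y$ converge in
probability in operator norm.
\item Suppose that $E$ is separable and either $2$-uniformly convex or of type
$2$, and that $W$ has no canonical projective lift. Then there are a separable
Hilbert space $V$ and a bounded linear $f:E\to\mathcal L(V)$ such that the
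It\^o equation $dY=f(dW)Y$ has a unique solution from each $y\in V$, but no
random bounded operator $U$ satisfies $Y_1=Uy$ a.s.\ for each $y$.
\end{enumerate}
\end{corollary}

We begin with the Gaussian facts that are used throughout
\cite{LedouxTalagrand1991,HNVW2017}. Let $g$ be an isonormal process on $H$
and $F$ a Banach space. The space $\gamma(H,F)$ consists of the operators
$y:H\to F$ for which $yg=\sum_kg(e_k)ye_k$ converges in $L^2$, with norm
$\ell(y)=\|yg\|_{L^2}$. It contains $u$ when $F=E$, finite-rank operators are
dense in it, and
\[
 \|y\|\le\ell(y),\qquad \ell(ByS)\le\|B\|\,\ell(y)\,\|S\|.
\]
By Anderson's inequality, enlarging the covariance of a centered Gaussian
vector makes its norm stochastically larger. For Banach-valued Gaussian
polynomials of degree at most two, and for their limits, all $L^p$ norms with
$p<\infty$ are equivalent, with constants depending only on the exponents.
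Convergence or boundedness in probability of such variables implies the same in
every such $L^p$. We call this \emph{equivalence of moments}. Finally, we use
Talagrand's convex hull theorem
\cite{Talagrand1987}, \cite[Chapter~12]{LedouxTalagrand1991}: there is an
absolute constant $L$ such that for each $y\in\gamma(H,E)$ one can find
$t_k\in H$ with
\begin{equation}\label{eq:talagrand}
 |t_k|\le\frac{L\,\ell(y)}{\sqrt{\log(k+1)}},\qquad
 \{y^*x^*:\|x^*\|\le1\}\subset\overline{\operatorname{conv}}\{\pm t_k:k\ge1\}.
\end{equation}

To prove the theorems, we reduce the lift to a single series. For
$a\in L^2(0,1)$ write $W(a)=\int a\,dW$. The functions
$c_m(t)=\sqrt2\cos((2m-1)\pi t)$ and $f_m(t)=\sqrt2\sin((2m-1)\pi t)$, $m\ge1$,
form an orthonormal basis of $L^2(0,1)$. Hence $G_m=W(c_m)$ and $G_m'=W(f_m)$
are independent copies of $G$. We write them as $ug_m$ and $ug'_m$, with
independent isonormal processes $g_m,g'_m$. For finite $I\subset\mathbb N$ and
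$y\in\gamma(H,F)$ put
\[
 \theta_m=\frac1{(2m-1)\pi},\qquad
 S_I(y)=\sum_{m\in I}\theta_m\,yg_m\wedge yg'_m,\qquad S_N=S_{[1,N]}(u).
\]
Note that $\theta_1+\dots+\theta_n\le\log(n+1)$.

\begin{lemma}\label{lem:lift}
For $\tau\in\{\hh,\pi\}$ the following are equivalent:
\textup{(a)} $A^D_{0,1}$ converges in probability in
$E\widehat\otimes_\tau E$ along the dyadic partitions;
\textup{(b)} $S_N$ converges in $L^2(\Omega;E\widehat\otimes_\tau E)$;
\textup{(c)} $W$ has a canonical $\tau$-lift.
In that case $A_{0,1}=\lim_NS_N$.
\end{lemma}

\begin{proof}
Identify kernels on $[0,1]^2$ with operators on $L^2(0,1)$. For a finite-rank
kernel $k=\sum a_i\otimes b_i$ put $\Gamma(k)=\sum W(a_i)\otimes W(b_i)$, so
that $\|\Gamma(k)\|_{2,\tau}\le C\ell(u)^2\|k\|_1$, where $\|k\|_1$ is the
trace norm. For a finite-rank orthogonal projection $P$, let $\mathcal F_P$ be
generated by the $W(Pa)$. If $k$ is antisymmetric, then
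$\E[\Gamma(k)\mid\mathcal F_P]=\Gamma(PkP)$, because $P^\perp kP^\perp$ has
trace zero.

Say that a $\sigma(W)$-measurable $Y\in L^2(\Omega;E\widehat\otimes_\tau E)$
\emph{represents} an antisymmetric kernel $k\in L^2([0,1]^2)$ if
$\E[Y\mid\mathcal F_P]=\Gamma(PkP)$ for all such $P$. If antisymmetric
finite-rank kernels $k_n$ tend to $k$ in $L^2$ and $\Gamma(k_n)\to Y$ in $L^2$,
then $Y$ represents $k$. Conversely, suppose that $Y$ represents $k$. Let $Q_j$
project onto the span of $c_m,f_m$, $m\le j$, and put $k_j=Q_jkQ_j$. Then
$\Gamma(k_j)\to Y$ by martingale convergence. For any finite-rank projections
$P_n\to I$ strongly,
\[
 \|Y-\Gamma(P_nkP_n)\|_{2,\tau}
 \le2\|Y-\Gamma(k_j)\|_{2,\tau}+C\ell(u)^2\|k_j-P_nk_jP_n\|_1 .
\]
Letting $n\to\infty$ and then $j\to\infty$ gives $\Gamma(P_nkP_n)\to Y$.

Let $k_{s,t}(r,r')=\frac12\operatorname{sgn}(r'-r)$ on $[s,t]^2$, and let it
vanish elsewhere. Let $P_D$ project onto the step functions of $D$. Then
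\[
 A^D_{s,t}=\Gamma(P_Dk_{s,t}P_D),\qquad
 k_{0,1}=\sum_m\theta_m\,c_m\wedge f_m,\qquad
 S_N=\Gamma(Q_Nk_{0,1}Q_N).
\]
By equivalence of moments, (a) and (b) are therefore both equivalent to
$k_{0,1}$ being represented by some $A_{0,1}$. Clearly (c) implies (a).

Assume (b). By Brownian scaling, each $k_{s,t}$ is represented by a variable
$A_{s,t}$ with the law of $(t-s)A_{0,1}$. We have
\[
 W^D_{s,t}=\E[W_{s,t}\mid\mathcal F_{P_D}],\qquad
 A^D_{s,t}=\E[A_{s,t}\mid\mathcal F_{P_D}].
\]
So the $L^p$ norms of these variables are $O((t-s)^{1/2})$ and $O(t-s)$,
uniformly in $D$, and they converge in $L^p$ to $W_{s,t}$ and $A_{s,t}$. Chen's
relation passes to the limit and shows that $(s,t)\mapsto A_{s,t}$ is
continuous into $L^p$. Since conditional expectations are contractions, the
convergence is uniform in $(s,t)$. Interpolating with the previous bounds gives,
for each $\beta<1/2$,
\[
 \|W_{s,t}-W^D_{s,t}\|_{L^p}\le\eps_D(t-s)^\beta,\qquad
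 \|\mathbb W_{s,t}-\mathbb W^D_{s,t}\|_{L^p}\le\eps_D(t-s)^{2\beta},
\]
where $\eps_D\to0$ with the mesh. The Kolmogorov criteria for rough paths and
for their distance \cite[Theorems~3.1 and~3.3]{FrizHairer2020}, with $p$ large,
yield (c).
\end{proof}

All three upper bounds start from the next lemma. It allows us to subtract from
the $m$th mode any centered Cameron--Martin vector of polynomially small energy,
which may depend nonlinearly on that mode.

\begin{lemma}\label{lem:remove}
Let $y,z\in\gamma(H,E)$. Let $\psi_m$ and $\psi'_m$ be centered $H$-valued
functions of $g_m$ and of $g'_m$, respectively, with
$\E|\psi_m|^2,\E|\psi'_m|^2\le8m^{1/4}$. Put $r_m=yg_m-y\psi_m$ and
$r'_m=zg'_m-z\psi'_m$. For real $\lambda_m$ and finite $I$,
\[
 \Bigl\|\sum_{m\in I}\lambda_m\,(yg_m\otimes zg'_m-r_m\otimes r'_m)\Bigr\|_{2,\pi}
 \le C\,\ell(y)\ell(z)\Bigl(\sum_{m\in I}\lambda_m^2m^{1/2}\Bigr)^{1/2}.
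\]
\end{lemma}

\begin{proof}
Let $\tilde g$ be a further independent isonormal process, with expectation
$\tilde\E$. Since $\tilde\E[\tilde g(\psi)\,y\tilde g]=y\psi$ for $\psi\in H$,
we have for all $x_m\in E$
\[
 \Bigl\|\sum_my\psi_m\otimes x_m\Bigr\|_\pi
 =\Bigl\|\tilde\E\Bigl[y\tilde g\otimes\sum_m\tilde g(\psi_m)x_m\Bigr]\Bigr\|_\pi
 \le\ell(y)\Bigl(\tilde\E\Bigl\|\sum_m\tilde g(\psi_m)x_m\Bigr\|^2\Bigr)^{1/2}.
\]
Now
\[
 yg_m\otimes zg'_m-r_m\otimes r'_m
 =y\psi_m\otimes zg'_m+yg_m\otimes z\psi'_m-y\psi_m\otimes z\psi'_m.
\]
For the first term take $x_m=\lambda_mzg'_m$. Given the $\psi_m$ and $\tilde g$,
the sum $\sum\tilde g(\psi_m)x_m$ has the law of
$(\sum\lambda_m^2\tilde g(\psi_m)^2)^{1/2}zg$. Its second moment is therefore
$\ell(z)^2\sum\lambda_m^2\E|\psi_m|^2$. The second term is symmetric to the
first. For the third take $x_m=\lambda_mz\psi'_m$. As the $\psi'_m$ are
independent and centered, the second moment is at most
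\[
 \|z\|^2\,\E\tilde\E\Bigl|\sum_m\lambda_m\tilde g(\psi_m)\psi'_m\Bigr|^2
 =\|z\|^2\sum_m\lambda_m^2\,\E|\psi_m|^2\,\E|\psi'_m|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Let $(\lambda_m)$ be nonnegative and nonincreasing, with
$\sum_{m\le n}\lambda_m\le\log(n+1)$ for all $n$. Then
$\lambda_m\le m^{-1}\log(m+1)\le1$, so $\sum\lambda_m^2m^{1/2}\le C$. We claim
that
\begin{equation}\label{eq:bilinear}
 \Bigl\|\sum_{m\le N}\lambda_m\,yg_m\otimes zg'_m\Bigr\|_{2,\hh}
 \le C\,\ell(y)\ell(z),\qquad y,z\in\gamma(H,E),\quad N\ge1.
\end{equation}
By density we may assume that $H$ is finite-dimensional, so that the $g_m$ are
standard Gaussian vectors. We may also assume $\ell(y)=\ell(z)=1$.

Choose $(t_k)$ for $y$ as in \eqref{eq:talagrand}, and let $P_m$ project onto
the span of $\{t_k:k^4\le m\}$. Put $\psi_m=P_mg_m$. Then
$\E|\psi_m|^2\le m^{1/4}$ and $r_m=yP_m^\perp g_m$. Consider the random
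seminorm
\[
 p(t)=\Bigl(\sum_{m\le N}\lambda_m\langle g_m,P_m^\perp t\rangle^2\Bigr)^{1/2},
 \qquad t\in H.
\]
By \eqref{eq:talagrand} and convexity,
\[
 \wk{(\sqrt{\lambda_m}\,r_m)_{m\le N}}=\sup_{\|x^*\|\le1}p(y^*x^*)
 \le\sup_kp(t_k).
\]
Since $P_m^\perp t_k=0$ for $m\ge k^4$,
\[
 \E\,p(t_k)^2\le|t_k|^2\sum_{m<k^4}\lambda_m
 \le\frac{L^2}{\log(k+1)}\cdot4\log k\le4L^2 .
\]
Moreover, $p(t_k)$ is a $|t_k|$-Lipschitz function of $(g_m)_{m\le N}$.
Gaussian concentration gives
\[
 \Prob\{p(t_k)>(2+s)L\}\le(k+1)^{-s^2/2},\qquad s>0.
\]
For $s\ge2$ the sum of these bounds over $k$ is at most $C2^{-s^2/2}$. Hence
$\E\sup_kp(t_k)^2\le C$. Define $\psi'_m$ and $r'_m$ from $z$ in the same way.
By the definition of $\hh$ and independence,
\[
 \Bigl\|\sum_{m\le N}\lambda_mr_m\otimes r'_m\Bigr\|_{2,\hh}^2
 \le\E\wk{(\sqrt{\lambda_m}\,r_m)}^2\;\E\wk{(\sqrt{\lambda_m}\,r'_m)}^2\le C.
\]
Lemma~\ref{lem:remove} and $\hh\le\pi$ now give \eqref{eq:bilinear}. This proves
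the upper bound in (ii).

Take $\lambda_m=\theta_m$, and choose finite-rank $u_n$ with
$\ell(u-u_n)\to0$ and $\ell(u_n)\le\ell(u)$. For fixed $n$, the sums
$S_{[1,N]}(u_n)$ converge in $L^2$, since they take values in a fixed
finite-dimensional space and $\sum\theta_m^2<\infty$. By \eqref{eq:bilinear},
\[
 \sup_N\|S_N-S_{[1,N]}(u_n)\|_{2,\hh}\le C\,\ell(u)\,\ell(u-u_n)\longrightarrow0.
\]
Thus $S_N$ converges in $L^2(\Omega;E\widehat\otimes_\hh E)$, and its limit has
norm at most $C\ell(u)^2$. Lemma~\ref{lem:lift} and \eqref{eq:GT} prove (i).

For the lower bound in (ii), let $G$ be the standard Gaussian vector in
$\ell_\infty^n$, so that $\E\|G\|^2\le C\log(n+1)$. Regard
$Z=\sum_{m\le n}\lambda_mG_m\otimes G'_m$ as an $n\times n$ matrix. A
factorization of $Z$ with bounded row norms shows that its trace norm is at
most $n\|Z\|_\hh$. Let $X$ and $X'$ be the matrices with columns $G_m$ and
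$G'_m$, $m\le n$. Since $\E\|X\|^2\le Cn$ in operator norm,
\begin{equation}\label{eq:cube}
 n^2\sum_{m\le n}\lambda_m=\E\tr(Z^{\mathsf T}XX'^{\mathsf T})
 \le n\,\E\bigl[\|Z\|_\hh\|X\|\,\|X'\|\bigr]\le Cn^2\|Z\|_{2,\hh}.
\end{equation}
Dividing by $n^2\log(n+1)$ completes the proof.
\end{proof}

Theorem~\ref{thm:universal}(i) cannot be deduced from exactness. For
$G=(\gamma_k/\log(k+1))_k$ in $c_0$, apply \eqref{eq:cube} with $\lambda_m=1$ to
the first $n$ coordinates. It gives
$\|\sum_{m\le n}G_m\otimes G'_m\|_{2,\pi}\ge cn/\log^2(n+1)$, so
\eqref{eq:exact} fails.

For Theorem~\ref{thm:criteria} it is convenient to invert the small-ball
function. Put $\varrho(R)=\inf\{\eps>0:\varphi(\eps)\le R\}$. By Fubini's
theorem, the integral in \eqref{eq:S} equals
$\frac12\int_0^\infty\min\{1,\varrho(R)\}^2(1+R)^{-1}dR$. As $\varrho$ is
nonincreasing, a change of variables shows that, for any $b,c>0$,
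\begin{equation}\label{eq:Ssum}
 \eqref{eq:S}\quad\Longleftrightarrow\quad\sum_{n\ge1}\frac{\varrho(bn^c)^2}n<\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:criteria}(i)]
We apply Lemma~\ref{lem:remove} with $y=z=u$ and $\lambda_m=\theta_m$. Since
$\sum\theta_m^2m^{1/2}<\infty$, it suffices by Lemma~\ref{lem:lift} to choose
$\psi_m,\psi'_m$ so that $\sum\theta_mr_m\otimes r'_m$ converges in
$L^2(\Omega;E\widehat\otimes_\pi E)$.

Assume \eqref{eq:S}. Let $B_E,B_H$ be the closed unit balls and $\Phi$ the
standard normal distribution function. Borell's inequality \cite{Borell1975}
states that $\mu(K+tB_H)\ge\Phi(\Phi^{-1}(\mu(K))+t)$ for closed $K$ and $t>0$.
For $R\ge1$ we have $\mu(2\varrho(R)B_E)\ge e^{-R}\ge\Phi(-\sqrt{2R})$, and so
\[
 \mu\bigl(2\varrho(R)B_E+\sqrt{8R}\,B_H\bigr)\ge\Phi(\sqrt{2R})\ge1-e^{-R}.
\]
The set $\sqrt{8R}\,B_H$ is compact in $E$. Choose a finite $\varrho(R)$-net in
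it. Let $\psi(x)$ be the first point of the net within distance $3\varrho(R)$ of
$x$, and let $\psi(x)=0$ if there is none. Then $|\psi|^2\le8R$ and
\[
 \E\|G-\psi(G)\|^2\le9\varrho(R)^2+(\E\|G\|^4)^{1/2}e^{-R/2}.
\]
Replacing $\psi(x)$ by $(\psi(x)-\psi(-x))/2$ preserves both bounds and makes
$\psi(G)$ centered. Use this function, with $R=m^{1/4}$, to define
$\psi_m=\psi(G_m)$ and $\psi'_m=\psi(G'_m)$. By independence and
\eqref{eq:Ssum},
\[
 \sum_m\theta_m\|r_m\otimes r'_m\|_{2,\pi}=\sum_m\theta_m\E\|r_m\|^2<\infty.
\]

Assume \eqref{eq:L} instead. Take $\psi_m=\sum_{k^4\le m}g_m(e_k)e_k$, and define
$\psi'_m$ likewise. With independent random signs $\epsilon_m$,
\[
 \sum_{m\in I}\theta_mr_m\otimes r'_m
 =\E_\epsilon\Bigl[\sum_{m\in I}\epsilon_m\sqrt{\theta_m}\,r_m
 \otimes\sum_{m\in I}\epsilon_m\sqrt{\theta_m}\,r'_m\Bigr].
\]
For fixed signs the two factors are independent. Each has the law of
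$\sum_ka_k\gamma_ke_k$, where $a_k^2=\sum_{m\in I,\,m<k^4}\theta_m$. We have
$a_k^2\le4\log k$, and $a_k=0$ when $k^4\le\min I$. By Anderson's inequality,
\[
 \Bigl\|\sum_{m\in I}\theta_mr_m\otimes r'_m\Bigr\|_{2,\pi}
 \le4\,\E\Bigl\|\sum_{k^4>\min I}\sqrt{\log k}\;\gamma_ke_k\Bigr\|^2 .
\]
An a.s.\ convergent Gaussian series converges in $L^2$, so the right side tends
to zero as $\min I\to\infty$.
\end{proof}

We turn to necessity. Suppose that $F$ has cotype $q$ and $y\in\gamma(H,F)$.
Choose unit vectors $e_1,e_2,\dots$ successively, so that $e_k$ maximizes
$\|ye\|$ among unit vectors $e$ orthogonal to its predecessors. This is possible
because $y$ is compact. If $P$ projects onto the span of the first $n$ of them,
then
\begin{equation}\label{eq:greedy}
 n\,\|yP^\perp\|^q\le\sum_{k\le n}\|ye_k\|^q\le C_F\,\ell(y)^q .
\end{equation}
For $y=u$, injectivity and \eqref{eq:greedy} show that $(e_k)$ is complete, so
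it is a regular basis.

If $E$ has nontrivial type, then $E$ and $E^*$ are $K$-convex, by Pisier's
theorem \cite{Pisier1982}, and both have finite cotype. We use $K$-convexity in
its dual form \cite{FTJ1979,HNVW2017}: for every $y\in\gamma(H,E)$ there is a
finite-rank $w:H\to E^*$ with
\begin{equation}\label{eq:Kconvex}
 \ell(w)\le1,\qquad \tr(w^*y)\ge C_E^{-1}\ell(y).
\end{equation}
Here $w^*$ is regarded as a map from $E$ to $H$.

The lower bounds only involve forms that factor through a Hilbert space. For
finite-rank contractions $v,v':E\to\ell_2$, let
$B_{v,v'}(x\otimes x')=\langle vx,v'x'\rangle$, and put
\[
 \|Z\|_*=\sup_{v,v'}|B_{v,v'}(Z)|\le\|Z\|_\pi .
\]
This norm does not increase when a contraction is applied to both factors.

\begin{lemma}\label{lem:lower}
Let $E$ have nontrivial type, let $(e_k)$ be an orthonormal basis of $H$, and
let $y\in\gamma(H,E)$ satisfy $\ell(y)\le1$ and $\|y\Pi_n\|\le n^{-\delta}$ for
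all $n\ge1$. Put $b_n=\ell(y\Pi_n)$. There are a constant $C$ and an integer $c\ge1$,
depending only on $E$ and $\delta$, such that
\begin{equation}\label{eq:onescale}
 b_{n^{2c}}^2\log n\le C\|S_{(n,n^2]}(y)\|_{2,*}+C/n,\qquad n\ge2.
\end{equation}
If $E$ is $2$-uniformly convex, then also
\begin{equation}\label{eq:allscales}
 \sum_{n\ge1}\frac{b_n^2}n\le C+C\sup_N\|S_{[1,N]}(y)\|_{2,*}.
\end{equation}
\end{lemma}

\begin{proof}
Let $q$ be an integer such that $E^*$ has cotype $q$, and fix an integer
$c\ge(2q+1)/\delta$. Given $m$, apply \eqref{eq:Kconvex} and then
\eqref{eq:greedy} on the range of $\Pi_{m^c}$. This gives a finite-rank
$w=w\Pi_{m^c}$ with $\ell(w)\le1$ and $\tr(w^*y)\ge b_{m^c}/C$, and a projection
$P\le\Pi_{m^c}$ of rank $m^{2q}$ with $\|wP^\perp\|\le Cm^{-2}$. Moreover,
\[
 |\tr(Pw^*y)|\le m^{2q}\,\|w\|\,\|y\Pi_{m^c}\|\le m^{-1}.
\]
Put $w_m=wP^\perp$ and $T_m=w_m^*y$. Then $\tr T_m\ge b_{m^c}/C-m^{-1}$, and
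$|\tr(T_m^2)|\le\|T_m\|_{\mathrm{HS}}^2\le\|w_m\|^2\ell(y)^2$. Consequently
\begin{equation}\label{eq:wm}
 \ell(w_m)\le1,\qquad\|w_m\|\le Cm^{-2},\qquad
 d_m:=(\tr T_m)^2-\tr(T_m^2)\ge C^{-1}b_{m^c}^2-Cm^{-2}.
\end{equation}

For a finite set $I$ and indices $j(m)$, $m\in I$, define random functionals and
a random form by
\[
 \xi_m=w_{j(m)}g_m,\qquad\xi'_m=w_{j(m)}g'_m,\qquad
 B(x\otimes x')=\sum_{m\in I}\xi_m(x)\xi'_m(x').
\]
Put $\Xi=\wk{(\xi_m)}$ and $\Xi'=\wk{(\xi'_m)}$. These are independent and
identically distributed, and $|B(Z)|\le\Xi\,\Xi'\|Z\|_*$. In
$\E B(yg_m\wedge yg'_m)$, a summand with index $i\ne m$ vanishes, because $\xi_i$
is centered and independent of the other factors. The summand with index $m$
equals
\[
 \E\xi_m(yg_m)\,\E\xi'_m(yg'_m)-\E[\xi_m(yg'_m)\,\xi'_m(yg_m)]=d_{j(m)}.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:duality}
 \sum_{m\in I}\theta_md_{j(m)}=\E B(S_I(y))\le\|S_I(y)\|_{2,*}\;\E\,\Xi^2 .
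\end{equation}

First take $I=(n,n^2]$ and $j(m)=n^2$. Chevet's inequality
\cite[Chapter~3]{LedouxTalagrand1991} gives
$\E\,\Xi\le\ell(w_{n^2})+|I|^{1/2}\|w_{n^2}\|\le C$, and hence $\E\,\Xi^2\le C$.
Since $\sum_{m\in I}\theta_m\asymp\log n$, \eqref{eq:onescale} follows from
\eqref{eq:wm} and \eqref{eq:duality}.

Now let $E$ be $2$-uniformly convex, and take $I=[1,N]$ and $j(m)=m$. We show
that $\E\,\Xi^2\le C$ uniformly in $N$. For this estimate we may renorm $E$. The
dual norm then has modulus of smoothness of power type $2$, so the derivative
$J$ of $\frac12\|\cdot\|^2$ on $E^*$ is Lipschitz, with constant $\kappa$, say
\cite[\S IV.5]{DGZ1993}. It is homogeneous of degree one, and
\begin{equation}\label{eq:smooth}
 \|x+\xi\|^2\le\|x\|^2+2\langle Jx,\xi\rangle+\kappa\|\xi\|^2,\qquad x,\xi\in E^*.
\end{equation}
Put
\[
 \eta_m=\sup\bigl\{|\langle Jx,\xi_m\rangle|:
 x\in\operatorname{span}(\xi_1,\dots,\xi_{m-1}),\ \|x\|\le1\bigr\}.
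\]
Given $\xi_1,\dots,\xi_{m-1}$, this is the supremum of a centered Gaussian
process that vanishes at $0$. Its increments have standard deviation at most
$\kappa\|w_m\|\,\|x-x'\|$, and its index set is covered by $(3/\eps)^m$ balls of
radius $\eps\le1$. Dudley's entropy bound and \eqref{eq:wm} give
$\E\eta_m^2\le Cm\|w_m\|^2\le Cm^{-3}$.

Let $\sum a_m^2\le1$, $x_m=\sum_{i\le m}a_i\xi_i$ and $M=\max_{m\le N}\|x_m\|$.
Summing \eqref{eq:smooth} along this sequence gives
\[
 M^2\le2M\sum_m|a_m|\eta_m+\kappa\sum_ma_m^2\|\xi_m\|^2 .
\]
Solving for $M$ and taking the supremum over $(a_m)$, we obtain
\[
 \Xi\le2\Bigl(\sum_m\eta_m^2\Bigr)^{1/2}+\sqrt\kappa\,\max_m\|\xi_m\|.
\]
By the Gaussian Poincar\'e inequality, $\operatorname{Var}\|\xi_m\|\le\|w_m\|^2$.
Hence
$\E\max_m\|\xi_m\|^2\le2\max_m\ell(w_m)^2+2\sum_m\|w_m\|^2\le C$, and so
$\E\,\Xi^2\le C$.

Inserting this bound and \eqref{eq:wm} in \eqref{eq:duality} bounds
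$\sum_mb_{m^c}^2/m$ by the right side of \eqref{eq:allscales}. Since $b_n$ is
nonincreasing, $\sum_nb_n^2/n\le2^c\sum_mb_{m^c}^2/m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criteria}(ii)--(iv)]
In each case $E$ has nontrivial type. Fix a regular basis. After multiplying $W$
by a constant, we may assume that $y=u$ satisfies the hypotheses of
Lemma~\ref{lem:lower}. Let $b_n=\ell(u\Pi_n)$. The vector $G$ is the independent
sum of $\sum_{k\le n}\gamma_ke_k$ and $\sum_{k>n}\gamma_ke_k$. The first has norm
at most $1/n$ when all $|\gamma_k|\le n^{-3/2}$, an event of probability at least
$(3n^{3/2})^{-n}$. The second has norm at most $2b_n$ with probability at least
$3/4$. Therefore
\begin{equation}\label{eq:ball}
 \varrho(Cn^2)\le2b_n+1/n,\qquad n\ge1.
\end{equation}
If $W$ has a canonical projective lift, Lemma~\ref{lem:lift} gives
\begin{equation}\label{eq:bounded}
 \sup_N\|S_N\|_{2,*}<\infty .
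\end{equation}

Let $E$ be $2$-uniformly convex. Then \eqref{eq:bounded} implies \eqref{eq:T} by
\eqref{eq:allscales}. Next, \eqref{eq:T} implies \eqref{eq:S} by \eqref{eq:ball}
and \eqref{eq:Ssum}. Finally, \eqref{eq:S} gives the lift by part (i). This
proves (ii).

Let $E$ have type $2$, with Gaussian type constant $K$, and assume
\eqref{eq:bounded}. For any contraction $v:E\to\ell_2$, the operator $vu$
satisfies the hypotheses of Lemma~\ref{lem:lower} in $\ell_2$, and
$\|S_{[1,N]}(vu)\|_*\le\|S_N\|_*$. Hence \eqref{eq:allscales} gives a constant
$M$, independent of $v$, such that
\begin{equation}\label{eq:images}
 \sum_k(\log k)\,|ve_k|^2\le\sum_n\frac1n\sum_{k>n}|ve_k|^2\le M .
\end{equation}
The passage from \eqref{eq:images} to \eqref{eq:L} is a standard separation
argument. Fix $n$, let $F\subset E$ be the span of $e_1,\dots,e_n$, and put
$Q=\sum_{k\le n}(\log k)\,e_k\otimes e_k$. Let $\mathcal C$ be the set of
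symmetric tensors in $F\otimes F$ that are dominated, as quadratic forms on
$F^*$, by some $\sum x_i\otimes x_i$ with $x_i\in F$ and $\sum\|x_i\|^2\le1$.
This set is closed and convex, and it contains $0$. Its polar consists of the
forms $x\mapsto|vx|^2$, where $v:F\to\ell_2$ is a contraction. By Maurey's
extension theorem \cite[Chapter~12]{DJT1995}, each such $v$ extends to $E$ with
norm at most $K$. The bipolar theorem and \eqref{eq:images} give
$Q\in K^2M\mathcal C$. By Anderson's inequality and the type $2$ inequality,
\[
 \E\Bigl\|\sum_{k\le n}\sqrt{\log k}\;\gamma_ke_k\Bigr\|^2\le K^4M
 \qquad\text{for all }n.
\]
A space of type $2$ does not contain $c_0$. By the
Hoffmann-J{\o}rgensen--Kwapie\'n theorem
\cite[Chapter~9]{LedouxTalagrand1991}, a Gaussian series with $L^2$-bounded
partial sums in such a space converges a.s. Thus \eqref{eq:L} holds, and part
(i) gives the converse. This proves (iii).

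For (iv), a canonical projective lift forces $\|S_{(n,n^2]}(u)\|_{2,\pi}\to0$.
By \eqref{eq:onescale} and monotonicity, $b_n^2\log n\to0$. By \eqref{eq:ball},
$\varrho(R)^2\log R\to0$ as $R\to\infty$. Taking $R=\varphi(\eps)/2$, for which
$\eps\le\varrho(R)$, gives $\eps^2\log\varphi(\eps)\to0$.

Finally, let $E$ be infinite-dimensional. By Dvoretzky's theorem it has
subspaces of dimensions $n_j=\lceil\exp(4^j)\rceil$ carrying Euclidean norms
with $|x|\le\|x\|\le2|x|$. Let $X_j$ be independent standard Gaussian vectors in
these subspaces, and put $G=\sum_j2^{-j}n_j^{-1/2}X_j$. The series converges in
$L^2$. For $\eps_j=2^{-j}/5$, Anderson's inequality and the Chernoff bound give
\[
 \Prob\{\|G\|\le\eps_j\}\le\Prob\{|X_j|\le\sqrt{n_j}/5\}
 \le(\sqrt e/5)^{n_j}\le e^{-n_j}.
\]
Thus $\eps_j^2\log\varphi(\eps_j)\ge1/25$, and the associated Wiener process has
no canonical projective lift.
\end{proof}

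\begin{proof}[Proof of Corollary~\ref{cor:flows}]
Part (i) is Lyons' continuity theorem applied to the canonical lift. For
$f\in C_b^3$, the solution is a Lipschitz function of the initial point and of
the projective rough path, with a constant that depends only on $f$ and on the
rough path norms \cite[Theorem~8.5]{FrizHairer2020}. Time reversal provides the
inverse flow. For linear $f$, the solution operator is the series of iterated
integrals, which depends continuously on the rough path \cite{Lyons1998}.

For (ii), the preceding proof derives \eqref{eq:T} and \eqref{eq:L} from
\eqref{eq:bounded} alone. Hence \eqref{eq:bounded} fails. Since $E$ is separable,
there are countably many forms $B_i=B_{v_i,v'_i}$ with
$\|Z\|_*=\sup_i|B_i(Z)|$ for all $Z\in E\otimes E$. On the Hilbert sum
$V=\bigoplus_i(\R\oplus\ell_2\oplus\R)$ define
\[
 f(x)(s_i,z_i,t_i)_i=\bigl(0,\;s_iv_ix,\;\langle z_i,v'_ix\rangle\bigr)_i .
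\]
Then $\|f(x)\|\le\|x\|$, and
$\sum_k|f(e_k)y|^2=\E|f(G)y|^2\le\ell(u)^2|y|^2$ for $y\in V$. The It\^o equation
therefore has a Lipschitz Hilbert--Schmidt coefficient and is uniquely solvable.
Start it from the unit vector with $s_i=1$. At time $1$, its coordinate $t_i$ is
\[
 \int_0^1\langle v_iW_r,d(v'_iW_r)\rangle
 =\alpha_i+\tfrac12B_i(G\otimes G)-\tfrac12\E B_i(G\otimes G),
 \qquad\alpha_i=\lim_NB_i(S_N).
\]
The limit exists in $L^2$ because $v_i$ and $v_i'$ have finite rank. If an
operator $U$ as in the statement existed, then
$\sup_i|\alpha_i|\le\|U\|+\|G\|^2+\E\|G\|^2<\infty$ a.s. Equivalence of moments,
applied to $(\alpha_i)_{i\le n}\in\ell_\infty^n$, would give
$\E\sup_i\alpha_i^2<\infty$. Since $B_i(S_N)=\E[\alpha_i\mid G_m,G'_m,\ m\le N]$,
Jensen's inequality would then give \eqref{eq:bounded}, a contradiction.
\end{proof}

\section*{Declaration of AI use}
This manuscript, including its proofs, was produced by an AI system (Claude,
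Anthropic). It has not been checked by an independent reader.

\end{document}
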